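\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\lk}{{\rm lk}}

\title[Perfect circle-valued Morse functions]{Perfect circle-valued Morse functions on closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed arithmetic hyperbolic manifold of sufficiently large even dimension $2m$ has a finite cover with a circle-valued Morse function whose critical points all have index $m$. This is the even-dimensional counterpart of virtual fibering. The proof also shows the following.
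\begin{enumerate}
\item For every $m$, a cocompact arithmetic lattice in ${\rm SO}(2m,1)$ virtually maps onto $\Z$ with a kernel of type $\FP_{m-1}(\Z)$. This is optimal.
\item In large odd dimension $2m+1$, a closed arithmetic hyperbolic manifold of simplest type virtually has a circle-valued Morse function with critical points of index $m$ and $m+1$ only.
\end{enumerate}
\end{abstract}

\maketitle

\section*{Introduction}

A circle-valued Morse function on a closed manifold $M$ has at least $|\chi(M)|$ critical points, and it is \emph{perfect} if it has no more than that. In odd dimension a perfect function is a fibration. A hyperbolic manifold of even dimension cannot fiber, because $\chi\neq 0$. Battista and Martelli \cite{BM} proposed perfect functions as the right substitute, and asked whether every finite-volume hyperbolic manifold has a finite cover that carries one. We answer this question for all closed arithmetic manifolds of large even dimension.

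\begin{teo}\label{main:teo}
There is an $n_0$ such that every closed arithmetic hyperbolic manifold of even dimension $2m\geq n_0$ has a finite cover $M$ with a Morse function $M\to S^1$ whose critical points all have index $m$. In particular this function is perfect.
\end{teo}

To our knowledge no closed hyperbolic manifold of dimension greater than four was known to have a perfect function. The algebraic part of the proof works in all dimensions. Recall that in even dimension every arithmetic hyperbolic manifold is of simplest type.

\begin{teo}\label{kernel:teo}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of dimension $n\geq 2$, and set $m=\lfloor n/2\rfloor$. A finite index subgroup of $\pi_1(M)$ has an epimorphism $\varphi$ onto $\Z$ whose kernel $K$ has these properties:
\begin{enumerate}
\item $K$ is of type $\FP_{m-1}(\Z)$;
\item if $n$ is odd, $K$ is of type $\FP$ over every field;
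\item if $n\geq n_0$, then $K$ is of type ${\rm F}_{m-1}$; if moreover $n$ is odd, $\varphi$ is induced by a Morse function with critical points of index $m$ and $m+1$ only.
\end{enumerate}
\end{teo}

For even $n$ no such kernel is of type $\FP_m(\Q)$, since Poincar\'e duality would force $\chi=0$. So (1) and (3) are sharp.

\subsection*{Fibering hyperbolic manifolds}
Closed hyperbolic 3-manifolds virtually fiber by Agol \cite{Ag13}. In higher dimension the known results concern particular manifolds, built from right-angled polytopes. There are cusped fibering examples in dimension 5 by Italiano -- Martelli -- Migliorini \cite{IMM} and in dimension 7 by Guo \cite{Guo}. Martelli \cite{Ma} has found a 5-dimensional example with pseudo-Anosov monodromy, and has asked how much of Thurston's picture survives in general dimension. Perfect functions were constructed in dimension 4 in \cite{BM}, and on cusped 6-manifolds by Italiano -- Migliorini \cite{IM}.

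The general results are homological, and hold over a field. By theorems of Kielak \cite{Ki20} and Fisher \cite{Fi}, the vanishing of $L^2$-Betti numbers gives Theorem \ref{kernel:teo}-(1) with $\Q$ in place of $\Z$; see also \cite{LMP}. For complex hyperbolic lattices, kernels with sharp finiteness properties were obtained by Llosa Isenrich -- Py \cite{LP} with K\"ahler methods.

\subsection*{Sketch of the proof}
Let $\Gamma=\pi_1(M)$. By a theorem of Pajitnov \cite{Pa}, we need a character $\varphi$ with finitely presented kernel whose integral Novikov complex is equivalent to a free module in degree $m$. We get it in four steps.

The first step concerns the analogue of $L^2$-homology over a field $\F$. This is homology with coefficients in the Hughes-free division ring $D_\Gamma\supset\F\Gamma$.

\begin{teo}\label{vanishing:teo}
Let $M$ be as in Theorem \ref{kernel:teo}. Up to finite covers, $H_i(\Gamma;D_\Gamma)=0$ for every field $\F$ and every $i\neq n/2$.
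\end{teo}

In characteristic zero this follows from Dodziuk's computation \cite{Do}. In positive characteristic it is predicted in \cite[Section 4]{Ki25}, while it fails for some other aspherical manifolds with special hyperbolic group \cite{AOS}. We attach to a hypothetical class a cycle in the sphere at infinity, reshape that cycle using reflections, and reach a contradiction by intersecting two copies of it.

The second step passes from fields to $\Z$, and is the heart of the matter. Vanishing over all fields is not enough. The polynomial $2-3t+2t^2$ is invertible in $\F((t))$ for every field $\F$, but not in $\Z((t))$: its roots have non-zero $2$-adic valuation. We exclude this phenomenon below the middle dimension, for characters that are combinations of totally geodesic hypersurfaces. The tool is a discrete valuation ring that links the division rings of characteristic $0$ and $p$. The first two steps are proved together, by induction on the dimension.

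In the third step we show that in large dimension a \emph{random} combination of hypersurfaces has finitely presented kernel. This is the only point where $n_0$ appears.

After these steps the Novikov homology is a stably free module in degree $m$. In the last step we make it free by passing to further covers.

\subsection*{Comments and open questions}
We do not prove that any odd-dimensional manifold fibers. Theorem \ref{kernel:teo} leaves critical points of two indices, which cancel over every field. Our argument for cancelling them over $\Z$ stops one degree short, because a hypersurface then has homology in degree $m$. Can $\varphi$ be chosen so that they cancel?

The constant $n_0$ is absolute, and we have not tried to estimate it. Does Theorem \ref{main:teo} hold for all $2m\geq 6$? Our proof reduces this to Proposition \ref{random:prop}. We do not treat cusped or non-arithmetic manifolds.

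Several ideas are borrowed. The induction by cutting along hypersurfaces goes back to Davis -- Okun \cite{DO}. Lemma \ref{Kielak:lemma} is a version of the theorem of Kielak \cite{Ki20}, and its proof uses orders as in Okun -- Schreve \cite{OS}. Over $\Q$, results related to Lemma \ref{Laurent:lemma} were obtained by Chen \cite{Ch}. Random coorientations were used by Jankiewicz -- Norin -- Wise \cite{JNW}, and Section \ref{random:section} is close in spirit to the percolation theorem of Ding -- Gwynne -- Zhuang \cite{DGZ}. Lemma \ref{free:lemma} is a twisted form of an argument of Lam \cite{Lam}.

\subsection*{Structure of the paper}
Section \ref{prelim:section} collects some preliminaries. In Section \ref{integers:section} we pass from fields to $\Z$. Sections \ref{flux:section} and \ref{vanishing:section} prove Theorem \ref{vanishing:teo}. In Section \ref{random:section} we construct finitely presented kernels, and in Section \ref{Morse:section} we prove Theorems \ref{main:teo} and \ref{kernel:teo}.

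\section{Preliminaries}\label{prelim:section}

\subsection{Arithmetic manifolds}
Let $k$ be a totally real number field. Let $\mathsf q$ be an anisotropic quadratic form over $k$, of signature $(n,1)$ at one place and definite at the others. The closed manifolds \emph{of simplest type} are those commensurable with some $M=\Gamma\backslash\Hy^n$, where $\Gamma<{\rm SO}^+(\mathsf q,\calO_k)$ is torsion-free and of finite index. We fix such a $\Gamma$, and replace it with finite index subgroups whenever convenient.

A hyperplane $H$ is \emph{rational} if it is orthogonal to a vector of $k^{n+1}$. Rational hyperplanes are dense, and their reflections commensurate $\Gamma$. The stabiliser $\Gamma_H$ is a cocompact lattice of simplest type in $H$, and we call the image of $H$ in $M$ a \emph{geodesic hypersurface}. A \emph{chamber} of a locally finite family of hyperplanes is a component of its complement. If a convex cocompact group preserves the family, the stabilisers of the chambers are convex cocompact.

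After passing to a finite index subgroup, the following facts hold.
\begin{itemize}
\item[(a)] The group $\Gamma$ is compact special \cite{BHW}. Hence it is residually torsion-free nilpotent, its convex cocompact subgroups are virtual retracts \cite{HW}, and their double cosets are separable \cite{Mi}.
\item[(b)] Any finitely many geodesic hypersurfaces become embedded and two-sided in a finite cover. If their lifts have compact chambers, we may also require that recording the hypersurfaces crossed by a loop embeds $\Gamma$ in a right-angled Coxeter group \cite{BHW,HW}.
\item[(c)] Let $P,Q<\Gamma$ be convex cocompact, with $P\cap gQg^{-1}=1$ for all $g\in\Gamma$. There are a finite index $\Gamma'<\Gamma$ and a homomorphism $\Gamma'\to P$ that is the identity on $P\cap\Gamma'$ and is trivial on every $gQg^{-1}\cap\Gamma'$ \cite[Theorem 1.6]{Sh}.
\item[(d)] Let a convex cocompact $P<\Gamma$ act cocompactly on a closed set $C$ that misses a rational hyperplane $I$. Then $\Gamma'I$ misses $C$ for some finite index subgroup $\Gamma'$ containing $P$.
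\end{itemize}
Fact (d) follows from (a), since the elements $g$ with $gI\cap C\neq\emptyset$ form finitely many double cosets $Pg\Gamma_I$.

\begin{lemma}\label{extension:lemma}
Let $H,I_1,\ldots,I_r$ be rational hyperplanes such that no translate of any $I_i$ meets $H$, and let $\varphi\colon\Gamma_H\to\Z$ be a homomorphism. There are a finite index $\Gamma'<\Gamma$ and a homomorphism $\Gamma'\to\Z$ that extends $\varphi|_{\Gamma'_H}$, has the same image, and vanishes on the stabilisers of all the $\Gamma$-translates of the $I_i$.
\end{lemma}
\begin{proof}
Call a convex cocompact subgroup \emph{remote} if its conjugates meet $\Gamma_H$ trivially. Each $\Gamma_{I_i}$ is remote. Let $Q,Q'$ be remote. Pick disjoint discs $U,U'\subset\partial\Hy^n$ so that every geodesic from $U$ to $U'$ crosses a fixed ball that misses $\Gamma H$. Conjugate $Q$ so that its limit set lies in the interior of $U$. After passing to a finite index subgroup, its non-trivial elements send the complement of $U$ into $U$. Do the same with $Q'$ and $U'$. By Klein combination $Q*Q'$ is convex cocompact. It is remote, because an element that is not conjugate into a factor has a conjugate whose axis goes from $U$ to $U'$.

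By induction one remote subgroup contains a conjugate of a finite index subgroup of each $\Gamma_{I_i}$. Apply (c) with $P=\Gamma_H$, restrict the resulting map to the preimage of $P\cap\Gamma'$, and compose with $\varphi$.
\end{proof}

\subsection{Division rings}
Fix a field $\F$ and a bi-invariant order on $\Gamma$. For $P\leq\Gamma$ let $D_P$ be the division closure of $\F P$ in the Malcev -- Neumann ring $\F((\Gamma))$. By looking at supports we see that
\begin{equation}\label{Linnell:eqn}
\text{elements of distinct cosets of $P$ are linearly independent over $D_P$.}
\end{equation}
By Hughes \cite{Hu}, any embedding of $\F\Gamma$ in a division ring that satisfies \eqref{Linnell:eqn} for all $P$ has division closure isomorphic to $D_\Gamma$. In particular the order is irrelevant, isomorphisms between subgroups extend to their division rings, and $g\mapsto g^{-1}$ extends to an anti-automorphism $x\mapsto\bar x$. Homology and cohomology with coefficients in $D_\Gamma$ therefore have the same dimension.

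If $\Gamma'<\Gamma$ has finite index then $D_\Gamma=\bigoplus gD_{\Gamma'}$. By Shapiro's Lemma, the (co)homology of a space with coefficients in $D_\Gamma$ is that of its $\Gamma'$-cover with coefficients in $D_{\Gamma'}$.

\begin{lemma}\label{local:lemma}
Let $P\leq\Theta\leq\Gamma$ with $P$ convex cocompact. If $w_1,\ldots,w_r\in D_\Gamma$ are left linearly independent over $D_P$, they are so over $D_{\Theta'}$ for some finite index $\Theta'<\Theta$ that contains $P$.
\end{lemma}
\begin{proof}
Choose $\Theta'\supset P$ so that the space of relations over $D_{\Theta'}$ has minimal dimension. Its reduced echelon basis is unchanged if we shrink $\Theta'$. Since $P$ is separable, each entry $x$ of this basis is supported on $P$, whichever order we use. It suffices to prove that $x\in D_P$.

We may suppose that there is a retraction $r\colon\Theta'\to P$. Order $\Theta'$ using a sequence of torsion-free nilpotent quotients $Q_c$. The series whose support maps finite-to-one onto a well-ordered subset of $Q_c$ form a ring $R_c$. A non-zero element of $R_c$ is invertible in $R_{c'}$ for large $c'$, because there its leading term is a monomial. So the finitely many operations that produce $x$ from $\F\Theta'$ all take place in one $R_c$.

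The map $g\mapsto(r(g),\bar g)$ induces a homomorphism $R_c\to\F((P\times Q_c))$, where $Q_c$ dominates the order. It sends $x$ to an element $x'\in D_{P\times Q_c}$, which is the same series transported to the graph $G_0\cong P$. Let $G_i$ be the product of $G_0$ with the $i$-th term of the upper central series of $Q_c$. Then $G_i$ is normal in $G_{i+1}$ with free abelian quotient, so $D_{G_{i+1}}$ is the Ore division ring of $D_{G_i}*(G_{i+1}/G_i)$. If $x'\in D_{G_{i+1}}$, write $bx'=a$ with $a,b$ in this crossed product and $b\neq0$. Comparing the terms on a single coset of $G_i$ gives $x'\in D_{G_i}$. By descending induction $x'\in D_{G_0}$, that is $x\in D_P$.
\end{proof}

\subsection{Novikov homology}
Let $C_*$ be the finite free right $\Z\Gamma$-complex of a triangulation of $M$. A character $\varphi\colon\Gamma\to\R$ assigns a \emph{height} to the cells of $\Hy^n$. The \emph{Novikov ring} of $\varphi$ over a ring $R$ consists of the series in $\Gamma$ with finitely many terms below each height.

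We say that $\varphi$ is \emph{$R$-good through degree $d$} if the homology of $C_*$ over the Novikov rings of $\varphi$ and $-\varphi$ vanishes in degrees $\leq d$. By truncating a contraction, vanishing for $\varphi$ is equivalent to the existence of a matrix $h$ over $R\Gamma$ such that
\begin{equation}\label{push:eqn}
T=1-\partial h-h\partial\quad\text{strictly raises the height on } C_{\leq d}.
\end{equation}
So goodness is an open condition, it passes to finite index subgroups, and a $\Q$-good character is $\Z[1/q]$-good for some integer $q>0$. An epimorphism onto $\Z$ is $R$-good through degree $d$ if and only if its kernel is of type $\FP_d(R)$, see \cite{BR,Fi}.

A \emph{geodesic class} is a real linear combination of characters dual to two-sided geodesic hypersurfaces. To \emph{perturb} it is to pass to a finite index subgroup and add $\varepsilon\psi$, where $\psi$ is a geodesic class and $\varepsilon>0$ is as small as we please. Perturbations preserve goodness. After one we may always rescale the class to an epimorphism onto $\Z$.

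\section{From fields to the integers}\label{integers:section}

In this section we prove the following.

\begin{prop}\label{integral:prop}
Suppose that $H_i(\Gamma;D_\Gamma)$ and $H_i(\Gamma_H;D_{\Gamma_H})$ vanish for all $i\leq d$, all prime fields, and all rational hyperplanes $H$. Then every geodesic class has a perturbation that is $\Z$-good through degree $d$.
\end{prop}

\subsection{An ordered tower}
Let $\varphi$ be a geodesic class. We may suppose that it is a combination of members of a family $S$ of hypersurfaces as in (b), with compact chambers. Set $\Gamma_0=\Gamma$. The members of $S$ lift to finitely many connected hypersurfaces of $\Gamma_j\backslash\Hy^n$. Let $N_j$ be the common kernel of their dual characters, and $\Gamma_{j+1}$ their common kernel modulo 2. These subgroups are normal in $\Gamma$, and $N_{j+1}\leq N_j\leq\Gamma_{j+1}$.

We have $\bigcap\Gamma_j=1$. Indeed, by repeated doubling, the Coxeter group in (b) has a chain of subgroups $W_j$ with trivial intersection, where $W_{j+1}<W_j$ is defined by the parity of the crossings with one $W_j$-orbit of walls \cite[Section 2]{Ag08}. By induction $\Gamma_j\leq W_j$.

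Set $G_j=\Gamma/N_j$ and $A_j=\Gamma_j/N_j$. The group $A_j$ is free abelian, and all its characters are geodesic classes. Order $A_0$ so that the elements with $\varphi>0$ are positive, and order each free abelian group $N_j/N_{j+1}$ arbitrarily. This gives compatible lexicographic left orders on the groups $G_j$. The order on $G_j$ is also right $A_j$-invariant, since $\Gamma_j$ centralises each layer.

\subsection{Periodic matrices}
We call $X\subset\Gamma_j$ \emph{small} if its image $\bar X\subset A_j$ lies within bounded distance of a cone spanned by finitely many positive elements, and the word length satisfies $|\gamma|\leq C(1+\|\bar\gamma\|)$ on $X$. By Gordan's Lemma, $\bar X$ then lies in finitely many translates of a finitely generated monoid of non-negative elements.

Such a cone is pointed, so some character $\psi$ of $A_j$ is positive on its generators. We say that $\psi$ is \emph{adapted} to $X$. It grows linearly with the word length on $X$, and so does $\varphi+\varepsilon\psi$ for every $\varepsilon>0$.

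Finite unions and products of small sets are small. If $X$ is small in $\Gamma_j$, then $X\cap\Gamma_{j+1}$ is small in $\Gamma_{j+1}$. To see this, lift multiples of the generators of the cone to $A_{j+1}$, and add to them large positive and negative multiples of a basis of $N_j/N_{j+1}$.

Let $\calR_j(R)$ be the ring of $\Gamma\times\Gamma$ matrices over $R$ that are invariant under right multiplication of both indices by $\Gamma_j$, and whose columns are supported on finitely many left translates of small sets. This is the ring of square matrices of size $[\Gamma:\Gamma_j]$ over the series with small support. Left multiplication gives
$$R\Gamma\subset\calR_0(R)\subset\calR_1(R)\subset\cdots$$
Under this inclusion the boundary matrices of $M$ become those of its $\Gamma_j$-cover. Finitely many elements of $\calR_j(R)$ are matrices over the Novikov ring of $\varphi+\varepsilon\psi$, when $\psi$ is adapted to their supports.

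\begin{lemma}\label{Neumann:lemma}
Suppose that $g'>g$ in $G_j$ for every non-zero entry $(g',g)$ of $U\in\calR_j(R)$. Then $\sum_l U^l$ converges in $\calR_j(R)$.
\end{lemma}
\begin{proof}
A term of $U^l$ corresponds to a path of length $l$ in the finite set $\Gamma/\Gamma_j$, which decomposes into a simple path and simple cycles. Each cycle contributes to $A_j$ a positive element in the image of a fixed small set. By Dickson's Lemma these positive elements lie in a monoid with finitely many positive generators. A character that is positive on the generators, and adapted to the small set, bounds linearly both $l$ and the total word length.
\end{proof}

\subsection{A division ring and a valuation ring}
Let $R$ be $\Q$ or $\Z/p^e$. The series on $G_j$ with well-ordered support form a finite free module over $R((A_j))$. Reduction modulo $N_j$ turns $x\in\calR_j(R)$ into an endomorphism $\pi_j(x)$ of this module.

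Let $E_j(R)$ be the ring of endomorphisms obtained from $R[G_j]$ by inverting the central elements that are non-zero (modulo $p$, in the second case). Since $G_j$ is orderable and virtually abelian, $E_j(R)$ is a division ring when $R$ is a field. Moreover $E_j(\Z/p^e)/p=E_j(\F_p)$. We define
$$\calE(R)=\Big\{x\in\bigcup_j\calR_j(R)\ \Big|\ \pi_j(x)\in E_j(R)\text{ for all large } j\Big\},\qquad \calO=\varprojlim_e\calE(\Z/p^e).$$

\begin{lemma}\label{DVR:lemma}
If $\F$ is a prime field, $\calE(\F)$ is a division ring containing $D_\Gamma$. In $\calO$ every non-zero element is a unit times a power of $p$. The division rings $\calO/p$ and $\calO[1/p]$ contain the rings $D_\Gamma$ over $\F_p$ and over $\Q$ respectively.
\end{lemma}
\begin{proof}
A non-zero $a\in\F[G_j]$ sends a series with lowest term $g$ to one with lowest term $\min({\rm supp}(a)g)$. This map $G_j\to G_j$ is a minimum of finitely many order automorphisms, so it is a bijection. Hence every non-zero element of $E_j(\F)$ acts bijectively on lowest terms.

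Let $x\in\calE(\F)$ be non-zero. For large $j$ we have $\pi_j(x)\neq0$, so no column of $x$ vanishes. A column has finitely many entries with lowest image in $G_j$. After increasing $j$ it has only one, because $\bigcap N_j=1$. These entries form a matrix $P$, which is an invertible monomial matrix by the previous paragraph. Then $xP^{-1}=1-U$ with $U$ as in Lemma \ref{Neumann:lemma}. So $x$ has an inverse, which lies in $\calE(\F)$.

An element of $\calE(\Z/p^e)$ that is non-zero modulo $p$ is invertible, since $p$ is nilpotent. An element of $\calE(\Z/p^{e+1})$ that is zero modulo $p$ is $p$ times an element of $\calE(\Z/p^e)$, since the same holds in every $E_j$. This gives the claim on $\calO$.

In all these division rings the closure of the group ring of $P\leq\Gamma$ consists of matrices supported on $\{(hg,g)\ |\ h\in P,\ g\in\Gamma\}$. So \eqref{Linnell:eqn} holds and the theorem of Hughes applies.
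\end{proof}

The whole construction can be repeated with the opposite order, which refines $-\varphi$. One character $\psi$ can be adapted to finitely many small sets for the first order while $-\psi$ is adapted to finitely many for the second. We deduce the following.

\begin{lemma}\label{Kielak:lemma}
Let $\F$ be a prime field. Given finitely many elements of $D_\Gamma$, every geodesic class has a perturbation $\varphi'$ such that they become matrices over the Novikov rings of $\pm\varphi'$. In particular, if $H_i(\Gamma;D_\Gamma)=0$ for $i\leq d$, we can make $\varphi'$ $\F$-good through degree $d$. \qed
\end{lemma}

\subsection{Laurent polynomials}
Let $t$ be a central variable. Given $\varphi\colon\Gamma\to\Z$, we let $g\in\Gamma$ act on $D_\Gamma[t^{\pm1}]$ as $gt^{\varphi(g)}$.

\begin{lemma}\label{Laurent:lemma}
Under the hypotheses of Proposition \ref{integral:prop}, let $\varphi=\sum_{a=1}^r n_a\psi_a$, where the $n_a$ are coprime integers and $\psi_a$ is dual to an embedded geodesic hypersurface $S_a$. Then $H_i(\Gamma;D_\Gamma[t^{\pm1}])=0$ for $i\leq d$.
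\end{lemma}
\begin{proof}
Write $D=D_\Gamma$. Let $g$ act on $D[s_1^{\pm1},\ldots,s_r^{\pm1}]$ as $g\prod s_a^{\psi_a(g)}$, and let $Q$ be the $i$-th homology with these coefficients. Fix $a$, and let $E$ be the division ring of rational functions over $D$ in the variables other than $s_a$. The twisted embedding of $\F\Gamma$ in $E$ satisfies \eqref{Linnell:eqn}, so $M$ and $S_a$ have no $E$-homology in degrees $\leq d$. By Mayer -- Vietoris the same holds for $M$ cut along $S_a$, and then $H_i(\Gamma;E[s_a^{\pm1}])=0$.

Therefore each $x\in Q$ is killed, for every $a$, by a non-zero polynomial that omits $s_a$. A monomial that is not divisible by the leading monomial of any of these polynomials has at least two bounded exponents. So the translates of $x$ by the monomials of degree $\leq l$ span a $D$-space of dimension $O(l^{r-2})$.

Change monomial coordinates to $t,s_2',\ldots,s_r'$, so that the exponent of $t$ in the action is $\varphi$. By the growth estimate, $x$ is killed by a non-zero polynomial in the $s'_a$ alone. Hence $H_i(\Gamma;D(s')[t^{\pm1}])=0$. The division closure of the twisted $\F\Gamma$ in $D(s')$ is again a copy of $D$, and the lemma follows.
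\end{proof}

\subsection{Proof of Proposition \ref{integral:prop}}
By Lemma \ref{Kielak:lemma} we may suppose that $\varphi$ is $\Z[1/q]$-good through degree $d$ for some $q$, and is as in Lemma \ref{Laurent:lemma}. We rebuild the tower for this $\varphi$. We treat the Novikov ring of $\varphi$; the opposite order takes care of $-\varphi$ at the same time.

Let $p$ be a prime dividing $q$. For $i\leq d$ the module $H_i(\Gamma;\calO[t^{\pm1}])$ is finitely generated, because the ring is Noetherian. By Lemmas \ref{DVR:lemma} and \ref{Laurent:lemma} it is both $p$-divisible and $p$-torsion, so it vanishes. Hence there is a matrix $k=\sum_{|l|\leq c}k_lt^l$, with $k_l$ over $\calO$, such that $\partial k+k\partial=1$ on $C_{\leq d}$.

Give the entry $(g',g)$ of a matrix the degree $\varphi(g')-\varphi(g)$. In the boundary operator this degree equals the exponent of $t$. So we may keep only the entries of $k_l$ that have degree $l$, and then set $t=1$. We have shown that for every $e$ there is a contraction of $C_{\leq d}$ over some $\calR_j(\Z/p^e)$ whose entries have degree in $[-c,c]$. The point is that \emph{$c$ does not depend on $e$}. The Chinese Remainder Theorem gives the same over $\Z/q^e$. We lift this contraction to an integer matrix $k$ with the same support, and get
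$$1-\partial k-k\partial=q^eB\quad\text{on }C_{\leq d}.$$
Here $B\in\calR_j(\Z)$ has entries of degree at most $c'$ in absolute value, with $c'$ independent of $e$.

By iterating \eqref{push:eqn} we find a matrix $h$ over $\Z[1/q]\Gamma$ such that $T=1-\partial h-h\partial$ raises the height on $C_{\leq d}$ by at least $c'+3$. Choose $e$ so that $q^eh$ is integral. Then choose $\psi$ adapted to $k$ and $B$, and set $\varphi'=\varphi+\varepsilon\psi$. Since $\psi$ is bounded below on the supports, for small $\varepsilon$ the matrix $B$ lowers the $\varphi'$-height by at most $c'+1$, while $T$ raises it by at least $c'+2$.

Let $z$ be an integral Novikov cycle for $\varphi'$ of degree $\leq d$. Then $Bz$ is a cycle, and
$$z-\partial\big(kz+q^ehBz\big)=q^eTBz.$$
The right-hand side is an integral cycle that is higher than $z$ by at least $1$. The chain in brackets is integral, and is lower than $z$ by a bounded amount. By iterating and summing we see that $z$ is a boundary. \qed

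\section{Fluxes at infinity}\label{flux:section}

In this section $n=2m+1\geq3$. We fix a field $\F$ and write $D=D_\Gamma$ and $\Sp=\partial\Hy^n=S^{2m}$.

\subsection{Test classes}
A \emph{test class} is an element $\alpha\in H^m_c(\Theta\backslash\Hy^n;D)$, where $\Theta<\Gamma$ is convex cocompact. We represent it by a $\Theta$-equivariant cocycle on $\Hy^n$ supported near the convex hull of the limit set of $\Theta$. We denote this limit set by $L(\alpha)$.

Let $\zeta$ be a reduced $(m-1)$-cycle in $\Sp\setminus L(\alpha)$. The cone over $\zeta$ from a point of $\Hy^n$ meets the support in a bounded set. The value of $\alpha$ on this cone is the \emph{flux} of $\alpha$ through $\zeta$, and it depends only on the class of $\zeta$ in $\Sp\setminus L(\alpha)$. By Alexander duality the fluxes are the linking numbers with a class $[\alpha]\in H_m(W;D)$, defined for every open $W\supset L(\alpha)$.

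\begin{defn}
A continuous map $f\colon\Sp\to\Sp$ is \emph{admissible} if the following holds. Let $\alpha$ be a test class, $W$ an open set containing $f(L(\alpha))$, and $\omega\in H^m(W;\F)$ a class with $\langle\omega,f_*[\alpha]\rangle\neq0$. Then there is a test class $\beta$ with $L(\beta)\subset W$ and $\langle\omega,[\beta]\rangle\neq0$.
\end{defn}

Compositions and uniform limits of admissible maps are admissible.

\subsection{Folds}
Let $\sigma$ be the reflection along a hyperplane $H$. The \emph{fold} $f$ along $H$ is the identity on one hemisphere, which we call the upper one, and is $\sigma$ on the other. Write a cycle as $\zeta=\zeta_++\zeta_-$ according to the hemispheres. Then
\begin{equation}\label{fold:eqn}
\lk(f_*x,\zeta)=\lk(x,\zeta_+-\sigma\zeta_+).
\end{equation}

\begin{lemma}\label{fold:lemma}
Folds are admissible.
\end{lemma}
\begin{proof}
By density we may suppose that $H$ is rational. Let $\alpha,W,\omega$ be as in the definition. Choose a compact polyhedral neighbourhood $W_0\subset W$ of $f(L(\alpha))$. On $W_0$ the class $\omega$ is the linking number with a cycle $\zeta\subset\Sp\setminus W_0$. Let $z_\pm$ be the cones over $\zeta_\pm$ from a point $o\in H$. By \eqref{fold:eqn} we have $\alpha(z_+-\sigma z_+)\neq0$.

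We first make the group $\sigma$-invariant. Let $C$ be a $\Theta$-cocompact convex set containing $o$ and the support of $\alpha$. Cover the complement of $U=f^{-1}({\rm int}\,W_0)$ with a finite $\sigma$-invariant family of rational half-spaces that miss $C\cup\sigma C$. By (d) there is a finite index $\Gamma'<\Gamma$, normalised by $\sigma$, such that the $\Gamma'$-translates of their boundaries miss $C$. Let $\hat\Theta<\Gamma'$ be the stabiliser of the chamber that contains $C$. It is normalised by $\sigma$, it contains $\Theta_0=\Theta\cap\Gamma'$, and its limit set lies in $U$.

Compose $\alpha$ with a left linear functional $D\to D_{\Theta_0}$ that does not kill the flux. Then sum the translates of the result over $\hat\Theta/\Theta_0$. The translate by $g$ takes values in $gD_{\Theta_0}$, so by \eqref{Linnell:eqn} the total flux is not zero. We may thus suppose that $\Theta=\hat\Theta$.

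We compute with a triangulation of $\Hy^n$ invariant under $\Gamma'$ and $\sigma$, so that $H$ is a subcomplex. Let $P=\Theta\cap\Gamma_H$. The values of $\alpha$ on the simplices of $H$, together with $\alpha(z_+)$ and $\alpha(\sigma z_+)$, span a finite-dimensional left $D_P$-space $V$. Lemma \ref{local:lemma} furnishes a finite index $\Theta'<\Theta$ containing $P$ and a left $D_{\Theta'}$-linear map $\pi\colon D\to D_{\Theta'}$ such that
$$\pi(V)\subset D_P,\qquad \pi\big(\alpha(z_+-\sigma z_+)\big)=1.$$
We may suppose that $\sigma$ normalises $\Theta'$. By separability we may also suppose that the other $\Theta'$-translates of $H$ miss a large ball around $o$, outside of which $z_+$ and $\sigma z_+$ miss the support of $\alpha$.

Conjugation by $\sigma$ extends to $D_{\Theta'}$. It fixes $D_P$ pointwise, since $\sigma$ centralises $P$. The cocycle
$$\beta(s)=\pi\alpha(s)-\sigma\big(\pi\alpha(\sigma s)\big)$$
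is $\Theta'$-equivariant. It vanishes on $H$, hence on $\Theta'H$, and $\beta(z_+)=1$. Restrict $\beta$ to the chamber of $\Theta'H$ that lies just above $o$, and extend it by zero. We get a test class for the stabiliser of that chamber. Its limit set lies in $U$ and in the closed upper hemisphere, hence in $W_0$. Its flux through $\zeta$ is $1$.
\end{proof}

\subsection{Isotopies}
Many small folds can imitate a flow.

\begin{lemma}\label{isotopy:lemma}
Diffeomorphisms of $\Sp$ that are isotopic to the identity are admissible.
\end{lemma}
\begin{proof}
Let $X\subset\Sp$ be a compact smooth domain and $\varrho$ the signed distance from $\partial X$, negative in $X$. We claim that for small $\delta$ a composition of folds sends $\{\varrho\leq\delta\}$ into $\{\varrho\leq\delta/2\}$, and is homotopic to the identity within $\{\varrho\leq\delta\}$.

Fix $r>0$ such that the balls of radius $2r$ tangent to $\partial X$ from outside miss the interior of $X$. For each point $p$ of a finite $\delta$-dense subset of $\partial X$, let $B_p$ be the tangent ball of radius $r$. We fold these balls onto their complements, one after the other. A point of $B_p$ with $\varrho\leq\delta$ lies within $O(\sqrt\delta)$ of $p$. The fold moves it by at most $3\delta$, in a direction close to $-\nabla\varrho$, so $\varrho$ decreases by at least half the distance travelled. Points of $X$ never move. Hence a point with $0<\varrho\leq\delta$ travels at most $8\delta$ in total. Choose $p$ within $2\delta$ of its initial position. Right after $B_p$ is folded the point lies outside $B_p$ and within $10\delta$ of $p$, so $\varrho=O(\delta^2)$ there. This proves the claim.

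Now let $f_t$ be an isotopy from the identity to $f$, and let $\alpha,W,\omega$ be as in the definition. Choose a smooth neighbourhood $X$ of $L(\alpha)$ with $f(X)\subset W$. One small $\delta$ works for all the domains $X_t=f_t(X)$, and $\omega$ determines a class on the $\delta$-neighbourhood of each. Subdivide $[0,1]$ so finely that the closed $\delta/2$-neighbourhood of each $X_t$ lies in the open $\delta$-neighbourhood of the next. Apply the claim and Lemma \ref{fold:lemma} at each step.
\end{proof}

By smoothing, the flows of time-dependent Lipschitz vector fields are also admissible.

\subsection{Spheres have no flux}
The oddness of $n$ is used here.

\begin{prop}\label{sphere:prop}
The flux of a test class $\alpha$ through any map $S^{m-1}\to\Sp\setminus L(\alpha)$ is zero.
\end{prop}
\begin{proof}
Suppose not. We use the Klein model in $\R^m\times\R^m\times\R$, and consider the discs
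$$B=\{(x,0,t)\},\qquad B'=\{(0,y,t)\},\qquad H=\{(x,y,0)\}.$$
By general position the map is homotopic to an embedding, which is isotopic to a round one. By Lemma \ref{isotopy:lemma} there are test classes $\alpha,\alpha'$ with limit sets very close to $\partial B,\partial B'$, and non-zero fluxes through $\partial(B'\cap H),\partial(B\cap H)$ respectively. They are supported in convex sets $C,C'$ that are very close to $B,B'$. The intersection $\Delta$ of their groups acts cocompactly on $C\cap C'$.

The pairing $(a,b)\mapsto\bar ab$ on $D$ is $\Gamma$-invariant. It defines a product
$$\alpha\smile\alpha'\in H^{2m}_\Delta\big(\Hy^n,\Hy^n\setminus(C\cap C');D\big)$$
with trivial action on the coefficients. Forget $\Delta$ and restrict to $H$, which meets $C\cap C'$ in a compact set. There $\alpha$ and $\alpha'$ are non-zero multiples of the Thom classes of two transverse $m$-discs. So the product is not zero. By Poincar\'e duality in $\Delta\backslash\Hy^n$, there is a $\varphi\in{\rm Hom}(\Delta,\F)$ with $\varphi\smile\alpha\smile\alpha'\neq0$.

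On the other hand, the derivation $g\mapsto\varphi(g)g$ of $\F\Delta$ extends termwise to Malcev -- Neumann series, and preserves $D_\Delta$. By choosing a basis of $D$ over $D_\Delta$ we extend it to an $\F$-linear map $\nabla\colon D\to D$ with $\nabla(gx)=\varphi(g)gx+g\nabla x$ for $g\in\Delta$. Let $u$ be a $0$-cochain with $u(gx)=u(x)+\varphi(g)$. The cochain $u\smile\alpha-\nabla\alpha$ is $\Delta$-equivariant and supported in $C$, and its coboundary is $\delta u\smile\alpha$. So $\varphi\smile\alpha=0$, a contradiction.
\end{proof}

\subsection{Homologically connected complexes have no flux}
We need to replace spheres with complexes that are highly connected only in a homological sense.

\begin{prop}\label{connected:prop}
There is a $k=k(m)$ with this property. Let $A_0\subset\cdots\subset A_k$ be simplicial complexes such that each inclusion is zero on $\tilde H_i(\,\cdot\,;\Z)$ for $i\leq m-2$. For every test class $\alpha$ and every map $A_k\to\Sp\setminus L(\alpha)$, the flux through any $\zeta\in\tilde H_{m-1}(A_0;\Z)$ is zero.
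\end{prop}
\begin{proof}
If $m\leq2$ then $\zeta$ is a sum of spherical classes. Let $m\geq3$. After dropping $A_0$ and some components, we may suppose that the complexes are connected. Let $Y_l$ be the mapping cone of the diagonal in $A_l\times A_l$. Then $\pi_1(Y_l)=H_1(A_l)$. By the K\"unneth formula, $Y_l\to Y_{l+2}$ is trivial on $\pi_1$ and on $\tilde H_i$ for $i\leq m-2$.

For $k$ large in terms of $m$, the map $Y_0\to Y_k$ factors through an $(m-2)$-connected complex. This is the standard eventual Hurewicz argument. If the terms of such a sequence are $(i-1)$-connected and $i\leq m-2$, the maps are zero on $\pi_i$. They then factor through $i$-connected complexes, which form a shorter sequence of the same kind.

So $\zeta\times{\rm pt}$ is spherical in $Y_k$. The sphere lies in $a\cup{\rm Cone}(b)$, where $a\subset A_k\times A_k$ is a finite complex of dimension $\leq m-1$ and $b$ is a full subcomplex of dimension $\leq m-2$ contained in the diagonal. Its class is given by a relative cycle $\eta$ of $(a,b)$. The two projections agree on $b$, so they define a map from the double $a\cup_b a$ to $A_k$. This map sends the double of $\eta$ to $\zeta$.

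Embed $a$ in the upper hemisphere so that it meets the equator in $b$, and embed the double by reflecting. After subdividing and perturbing, the given map from the double to $\Sp\setminus L(\alpha)$ is also a simplexwise linear embedding in $\R^{2m}$. Since $2(m-1)+2\leq2m$, a generic motion of the vertices joins the two embeddings through embeddings, and it extends to a Lipschitz flow.

If the flux through $\zeta$ is not zero, Lemma \ref{isotopy:lemma} gives a test class whose limit set misses $a\cup\sigma a$, with non-zero flux through $\eta-\sigma\eta$. Place ${\rm Cone}(b)$ in the lower hemisphere. By \eqref{fold:eqn} and Lemma \ref{fold:lemma} there is a test class whose limit set misses $a\cup{\rm Cone}(b)$, with non-zero flux through the sphere. This contradicts Proposition \ref{sphere:prop}.
\end{proof}

\section{The vanishing theorem}\label{vanishing:section}

\subsection{Restriction to a hyperplane}
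We now produce a flux from a class that survives on a hyperplane.

\begin{prop}\label{restriction:prop}
Let $n=2m+1$, and let $H$ be a rational hyperplane. Suppose that $\Lambda=\Gamma_H$ virtually has an epimorphism $\varphi$ onto $\Z$ with kernel $K$ of type $\FP_{m-1}(\Z)$. Then the restriction $H^m(\Gamma;D_\Gamma)\to H^m(\Lambda;D_\Gamma)$ is zero.
\end{prop}
\begin{proof}
Suppose not. By Shapiro's Lemma the restriction stays non-zero if we pass to finite index subgroups, so we may suppose that $\varphi$ is defined on $\Lambda$.

\emph{Some compact cycles.} Exhaust $H$ by $K$-cocompact subcomplexes. By Brown's criterion \cite{Br}, we can choose them so that each inclusion is zero on $\tilde H_i(\,\cdot\,;\Z)$ for $i\leq m-2$. By induction on the degree there are a member $A_0$ of the exhaustion and a $K$-equivariant augmented chain map $r\colon C_{\leq m-1}(H)\to C_*(A_0)$. There is also a $K$-equivariant homotopy $h$ in $H$ with $\partial h+h\partial=1-r$ on $C_{\leq m-1}(H)$. For every $m$-simplex $s$ of $H$, the chain $s-h\partial s$ has boundary $r\partial s$. Let $A_0\subset\cdots\subset A_k$ be as in Proposition \ref{connected:prop}.

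\emph{Some half-spaces.} The normal rays on one side of $H$ define a $\Lambda$-equivariant map $e$ from $H$ to an open hemisphere. Cover $e(A_k)$ with the $K$-translates of finitely many open discs, bounded by rational hyperplanes $I_1,\ldots,I_l$ disjoint from $H$. By (d) we may suppose that no translate of any $I_i$ meets $H$. By Lemma \ref{extension:lemma} we may suppose that $\varphi$ extends to $\Gamma$ and vanishes on every $\Gamma_{I_i}$. This last step shrinks $\Lambda$ and $K$, so we enlarge the list $I_i$ by finitely many translates and rescale $\varphi$.

\emph{A dimension count.} Set $\Gamma_N=\varphi^{-1}(N\Z)$, $\Lambda_N=\Lambda\cap\Gamma_N$, and $D_N=D_{\Gamma_N}$. By Shapiro's Lemma the map $H^m(\Gamma_N;D_N)\to H^m(\Lambda_N;D_N)$ has rank at least $N$ over $D_N$. The further restriction to $K$ has kernel of dimension at most $\dim H^{m-1}(K;D_N)$, which is bounded independently of $N$. The image of $I_1\cup\cdots\cup I_l$ in $\Gamma_N\backslash\Hy^n$ has a bounded number of cells, because $\Gamma_{I_i}<\Gamma_N$. So for large $N$ there is a $\Gamma_N$-equivariant cocycle $\alpha$ that vanishes on all the hyperplanes $\Gamma_NI_i$ and is non-zero in $H^m(K;D_N)$.

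\emph{The contradiction.} Restrict $\alpha$ to the chamber of these hyperplanes that contains $H$, and extend it by zero. This is a test class whose limit set misses $e(A_k)$. For a chain $c$ in $A_0$, let $Pc$ be the infinite prism swept by the normal rays over $c$, oriented so that $\partial Pc=-c-P\partial c$. The value $\alpha(Pc)$ is well defined, since the rays leave the chamber. By Proposition \ref{connected:prop} the flux through $e(r\partial s)$ vanishes, that is
$$\alpha(s)-\alpha(h\partial s)+\alpha(Pr\partial s)=0$$
for every $s$. So $\alpha|_H$ is the coboundary of the $K$-equivariant cochain $\alpha\circ h-\alpha\circ P\circ r$. This contradicts the choice of $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{vanishing:teo}}
We prove the following by induction on $n$, for all fields at once.
\begin{equation*}
H^i_c(M\setminus S;D_\Gamma)=0\text{ if $2i<n$ and $S$ is a finite union of geodesic hypersurfaces.}\tag{$V_n$}
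\end{equation*}
The theorem then follows from the case $S=\emptyset$ and Poincar\'e duality. The statement is insensitive to finite covers. It holds for $n=1$, because $g-1$ is invertible for $g\neq1$.

We may suppose that $S$ is the union of the first few members of a list $S_1,\ldots,S_l$ of distinct embedded hypersurfaces that cut $M$ into open convex polytopes. Set $U_j=M\setminus(S_1\cup\cdots\cup S_j)$. We omit the coefficients. We have $H^i_c(U_l)=0$ for $i<n$, and exact sequences
$$H^i_c(U_{j+1})\longrightarrow H^i_c(U_j)\longrightarrow H^i_c(U_j\cap S_{j+1}).$$
It suffices to show that the second map is always zero. If $2i<n-1$, its target vanishes by $(V_{n-1})$.

There remains the case $n=2m+1$, $i=m$. The map $H^m_c(U_j\cap S_{j+1})\to H^m(S_{j+1})$ is injective. Indeed, we can put back the hypersurfaces one at a time, and the kernels come from groups $H_c^{m-1}$ in dimension $2m-1$, which vanish by $(V_{2m-1})$. So it suffices to show that $H^m(M)\to H^m(S_{j+1})$ is zero. By $(V_{2m})$ and $(V_{2m-1})$, Proposition \ref{integral:prop} applies to each component of $S_{j+1}$ with $d=m-1$. This gives the hypothesis of Proposition \ref{restriction:prop}, which concludes the proof. \qed

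\section{Finitely presented kernels}\label{random:section}

Let $X$ be the 2-skeleton of a fine $\Gamma$-invariant triangulation of $\Hy^n$. A \emph{height function} for $\varphi$ is a continuous $f\colon X\to\R$ with $f(gx)=f(x)+\varphi(g)$.

\begin{prop}\label{random:prop}
There is an $n_0$ with this property. If $n\geq n_0$, then after passing to a finite index subgroup there are a geodesic class $\varphi$, a height function $f$, and equivariant maps $P_\pm\colon X\to X$ with $\pm(f\circ P_\pm-f)\geq1$.
\end{prop}

This condition is stable under perturbation, and it implies that the kernel is finitely presented when $\varphi$ is rational. Indeed $P_+$ is equivariantly homotopic to the identity on the 1-skeleton, through a homotopy that lowers $f$ by at most some $c$. A loop in $\{f\geq t\}$ is therefore homotopic within $\{f\geq t-c\}$ to all its iterates, and a high iterate of a filling disc lies in $\{f\geq t\}$. The same applies to pairs of points and to $-f$. So $\pm\varphi\in\Sigma^2(\Gamma)$, and Renz's theorem \cite{Re} applies.

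In this section $C$ denotes absolute constants, and $n$ is large.

\subsection{A random height function}
We use the half-space model with coordinates $(x,h)\in\R^{n-1}\times\R_+$ and base point $o=(0,1)$. Set $G={\rm SO}^+(n,1)$, $\lambda=n^{-20}$, and $\rho=n^{10}$.

A hyperplane is a hemisphere with centre $c$ and radius $r$. Consider the invariant measure $\mu=dc\,dr/(\omega r^n)$, where $\omega$ is the volume of the unit ball of $\R^{n-1}$. The hyperplanes that separate two points have measure equal to their distance. The hemispheres with $r\geq r_0$ whose boundary passes within $s\leq r_0/n$ of the origin have measure at most $Cns/r_0$. Let $E_1$ and $E_2$ be the sets of hyperplanes that meet the ball $B(o,5)$ and also meet, respectively,
$$\text{the horoball }\{h\geq\rho\},\qquad\text{the cylinder }\{|x|\leq2\lambda,\ h\leq\lambda\}.$$
Both have measure at most $Cn^{-9}$.

Distinct closed geodesic hypersurfaces equidistribute in $M$, by Mozes -- Shah \cite{MS}. So there are an orbit $\calW$ of rational hyperplanes and a multiple $\nu=c_0\cdot\#$ of its counting measure such that
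\begin{gather}
\nu(gE_1),\ \nu(gE_2)\leq Cn^{-9}\quad\text{for all } g\in G,\label{E:eqn}\\
\big|\nu\{\text{separating $p$ from $p'$}\}-d(p,p')\big|\leq n^{-9}\quad\text{if } d(p,p')\leq100\log n.\label{Crofton:eqn}
\end{gather}
After shrinking $\Gamma$ we can coorient $\calW$ invariantly. Let $\chi_p(H)$ be $1$ if $p$ lies on the positive side of $H$ and $0$ otherwise. Given weights $\varepsilon_H$, we define a function $f$ up to a constant by
$$f(p)-f(p')=\sum_{H\in\calW}\varepsilon_H\big(\chi_p(H)-\chi_{p'}(H)\big).$$
For now the $\varepsilon_H$ are independent centred Gaussians of variance $c_0$, so covariances are scalar products in $L^2(\nu)$. By \eqref{Crofton:eqn}, up to an error $Cn^{-9}$ and for points at distance at most $100\log n$, we have
\begin{equation}\label{four:eqn}
\langle\chi_a-\chi_b,\chi_p-\chi_{p'}\rangle=\tfrac12\big(d(b,p)-d(a,p)+d(a,p')-d(b,p')\big).
\end{equation}

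\subsection{Pushing one triangle}
Let $\tau$ be a triangle and $g_0\colon\tau\to G$ a Lipschitz map. We push $\tau$ towards infinity, steering it in the directions where $f$ increases.

Set $d=\lfloor(n-1)/3\rfloor$ and fix disjoint sets $J_0,J_1,J_2\subset\{1,\ldots,n-1\}$ of size $d$. Let $\tau_j$ be the $(k_0+jk)$-th barycentric subdivision of $\tau$, with $k_0,k\geq1$ to be chosen. Its vertices have colours $0,1,2$, given by the dimensions of the simplices of the previous subdivision.

Suppose that $g_j\colon\tau\to G$ is defined. For a vertex $v$ of $\tau_j$ of colour $c$, and for $i\in J_c$, consider the \emph{probe} with endpoints
$$a=g_j(v)(e_i,1),\qquad b=g_j(v)(-e_i,1).$$
Let $\theta_{v,i}$ be the function $\chi_a-\chi_b$, set to zero on the hyperplanes that meet the horoball $g_j(v)\{h\geq\rho\}$. Define
$$\xi_{v,i}=\sum_H\varepsilon_H\theta_{v,i}(H),\qquad u_j(v)=\frac1{\sqrt d}\sum_{i\in J_c}{\rm sign}(\xi_{v,i})\,e_i.$$
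Extend $u_j$ linearly to the triangles of $\tau_j$. Let $g_{j+1}(y)$ be $g_j(y)$ composed on the right with the similarity $x\mapsto u_j(y)+\lambda x$, and set $p_j(y)=g_j(y)o$. The construction commutes with restriction to faces.

Measure Lipschitz constants on each triangle of $\tau_j$ using its barycentric coordinates and a left-invariant metric on $G$. Passing from $g_j$ to $g_{j+1}$ sends a constant $L$ to at most $n^C(L+1)$. Then $k$ subdivisions multiply it by at most $C(2/3)^k$. So we can choose $k\leq C\log n$, and $k_0$ depending on $g_0$, so that $g_j(y)^{-1}g_j(y')$ moves the points of $B(o,1)$ by at most $n^{-9}$ whenever $y,y'$ lie in one triangle of $\tau_j$.

Let $x_0$ be a point that lies in all the horoballs $g_0(y)\{h\geq\rho\}$. Let $\calW_\tau\subset\calW$ contain the supports of all the functions $\theta_{v,i}$ that can possibly occur. For $R\in\mathbb N$ set
$$\Phi(y)=\sum_{H\in\calW_\tau}\varepsilon_H\big(\chi_{p_R(y)}(H)-\chi_{x_0}(H)\big).$$
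We say that $\tau$ \emph{succeeds} if $\Phi(y)\geq R$ at every vertex $y$ of $\tau_R$.

\begin{lemma}\label{gain:lemma}
If $n\geq n_0$ and $R$ is large, $\tau$ succeeds with probability at least $1-e^{-R}$.
\end{lemma}
\begin{proof}
Fix $y$, and nested triangles of $\tau_0,\ldots,\tau_{R-1}$ containing it. The path $p_j(y)$ is determined by $3d$ signs at each level, those of the probes at the three vertices. Prescribe a string $s$ of $3dR$ signs. It determines all these probes and the point $p_R(y)$, hence a Gaussian vector $(\xi,\Phi)$. The process follows $s$ precisely when $s_i\xi_i>0$ for every coordinate.

The horoball used by a probe of level $j$ contains $x_0$ and all the probes of earlier levels. So the functions $\theta$ of distinct levels have disjoint supports, and the levels of $\xi$ are independent.

Consider one level $j$, in the coordinates where $g_j(y)$ is the identity. By \eqref{E:eqn}, \eqref{Crofton:eqn} and \eqref{four:eqn}, the covariance matrix of its $3d$ variables is $\ell I$ up to errors $Cn^{-9}$, where $\ell={\rm arccosh}\,3<1.8$.

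We now estimate $c_i={\rm Cov}(\xi_i,\Phi)=\langle\theta_{v,i},\chi_{p_R(y)}-\chi_{x_0}\rangle$. We may replace $x_0$ with the point $g_j(v)(0,\rho^2)$ of the same horoball, which is equidistant from the ends of the probe. Write $u=u_j(y)$. The points $p_R(y)$ and $p_{j+1}(y)=(u,\lambda)$ lie in a translate of the cylinder defining $E_2$. By \eqref{E:eqn} we may replace the first with the second, and forget the horoball, at a cost $Cn^{-9}$. We have
$$\cosh d\big((u,\lambda),(\pm e_i,1)\big)=\frac{A\mp2u_i}{2\lambda},\qquad A=|u|^2+2+\lambda^2\leq4.$$
Since $s_iu_i\geq0$, formula \eqref{four:eqn} gives
$$s_ic_i\geq\frac12\log\frac{A+2|u_i|}{A-2|u_i|}-Cn^{-9}\geq\frac{|u_i|}2-Cn^{-9}.$$
The three colours use disjoint coordinates, so $\sum|u_i|=\sqrt d$. Therefore the sum of the $s_ic_i$ over the level is at least $\sqrt d/2-1$.

The density of the level is at most twice that of $3d$ independent Gaussians $Z$ of variance $\ell+n^{-2}$. By log-concavity there is a $\kappa>1/2$ with ${\rm Pr}(Z>z)\leq e^{-\kappa z}/2$ for all real $z$. Hence
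$${\rm Pr}\big(s_i\xi_i>s_ic_i\text{ for all $i$ in the level}\big)\leq2^{-3d}e^{2-\sqrt d/4}.$$
By the Gaussian change of mean formula,
$${\rm E}\big[e^{-\Phi};\ s_i\xi_i>0\ \forall i\big]=e^{{\rm Var}(\Phi)/2}\,{\rm Pr}\big(s_i\xi_i>s_ic_i\ \forall i\big).$$
By \eqref{Crofton:eqn} we have ${\rm Var}(\Phi)\leq CR\log n$ for large $R$. Summing over the $2^{3dR}$ strings, we get
$${\rm Pr}\big(\Phi(y)<R\big)\leq e^R\,{\rm E}\big[e^{-\Phi(y)}\big]\leq\exp\big(R(C\log n-\sqrt d/4)\big).$$
For large $R$ the subdivision $\tau_R$ has at most $e^{CR\log n}$ vertices. The lemma follows when $\sqrt d$ exceeds a suitable multiple of $\log n$.
\end{proof}

\subsection{Proof of Proposition \ref{random:prop}}
The covers we need have exponentially many triangles, so the estimate of Lemma \ref{gain:lemma} is not yet enough. We remedy this by giving each triangle many independent trials.

\emph{The covers.} For every $C_1$ there is an integer $B$ with this property. For all large $R$, some congruence subgroup $\Gamma_R$ of index at most $e^{BR}$ identifies no two hyperplanes of $\calW$ that meet a common ball of radius $C_1R$. Indeed, after translating the ball, their integral normal vectors have all their conjugates exponentially bounded in $R$, so they are distinct modulo an integer of exponential size. We fix $C_1=C\log n$ with $C$ large, and the corresponding $B$. We now take the weights $\varepsilon_H$ to be $\Gamma_R$-invariant, and independent on distinct orbits. Then $f$ is equivariant for a geodesic class $\varphi$ of $\Gamma_R$. With probability tending to $1$, all the weights are at most $R^{2/3}$ in absolute value.

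\emph{The trials.} By residual finiteness we may suppose from the start that $\Gamma$ lifts to ${\rm Spin}(n,1)$. Then there is an equivariant Lipschitz frame field $g\colon X\to G$ with $g(y)o=y$. Let $\hat X\to X$ be the complex that has $N$ vertices above each vertex of $X$, and contains all the lifts of all the simplices. We choose $N$ larger than $3B$ times the number of triangles at any vertex.

Let $w\colon\hat X\to\R^{n-1}$ be a generic $\Gamma$-invariant simplexwise linear map. For $y\in\hat X$ above $\bar y$, let $g_0(y)$ be $g(\bar y)$ composed on the right with $x\mapsto w(y)+e^{-T}x$. As $T\to\infty$ the point $p_0(y)$ tends to $g(\bar y)(w(y),0)\in\partial\Hy^n$. Since $n-1>4$, disjoint lifts $\tau$ of one triangle of $X$ have disjoint limits. Choose disjoint neighbourhoods $O_\tau$ of these limits. Let $\calW_\tau$ consist of the hyperplanes with boundary in $O_\tau$, and let $x_0$ be a vertex of the triangle of $X$. We fix $T$ so large that the hypotheses of Lemma \ref{gain:lemma} hold, and that all the points $p_j(y)$ are visually very close to the limit of $\tau$. None of this depends on $R$.

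For large $R$, all the hyperplanes that matter for the lifts of one triangle meet a ball of radius $C_1R$. So pairwise disjoint lifts succeed independently, and $B+1$ given ones all fail with probability at most $e^{-(B+1)R}$. There are $O(e^{BR})$ orbits of triangles. Hence with probability tending to $1$ no triangle of $X$ has $B+1$ disjoint lifts that fail. The failing lifts of each triangle are then all incident to a set of at most $3B$ vertices. By the choice of $N$, there is a $\Gamma_R$-equivariant simplicial section $X\to\hat X$ whose triangles all succeed.

\emph{The push.} Let $P_+\colon X\to\Hy^n$ be this section followed by $p_R$. A hyperplane that separates $x_0$ from $p_R(y)$ and is not in $\calW_\tau$ has visual diameter bounded from below, so there are boundedly many of them. Therefore
$$f(P_+(y))\geq f(y)+R-O(R^{2/3})\quad\text{for all } y\in X.$$
Making $f$ continuous and homotoping $P_+$ equivariantly into $X$ costs another $O(R^{2/3})$. The same argument applied to the weights $-\varepsilon_H$ gives $P_-$. \qed

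\section{The Morse function}\label{Morse:section}

We use the following theorem of Pajitnov \cite[Theorem 0.12]{Pa}, see also \cite[Theorem 1.2]{Sc}. Let $n\geq6$, and let $\varphi\colon\Gamma\to\Z$ be an epimorphism with finitely presented kernel. Suppose that the integral Novikov complex of $\varphi$ is simple homotopy equivalent to a finite free based complex $E_*$ concentrated in degrees $2,\ldots,n-2$. Then $\varphi$ is induced by a Morse function with ${\rm rk}\,E_i$ critical points of index $i$.

In our case every homotopy equivalence is simple. Indeed ${\rm Wh}(\Gamma)=0$ by Farrell -- Jones \cite{FJ}, so the Whitehead group of the Novikov ring vanishes by Pajitnov -- Ranicki \cite{PR}.

\subsection{Proof of Theorem \ref{kernel:teo}}
We start with the class of Proposition \ref{random:prop} if $n\geq n_0$, and with any non-zero geodesic class otherwise. By Theorem \ref{vanishing:teo} and Proposition \ref{integral:prop}, we can perturb it so that it is $\Z$-good through degree $m-1$. This gives (1). A finitely presented group of type $\FP_{m-1}(\Z)$ is of type ${\rm F}_{m-1}$, so we also get the first part of (3).

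Let $n$ be odd. By Theorem \ref{vanishing:teo} and Lemma \ref{Kielak:lemma}, a further perturbation is $\Z[1/q]$-good in all degrees for some $q$. One more perturbation for each prime dividing $q$ gives (2).

By Poincar\'e duality the integral Novikov cohomology vanishes in degrees $\geq m+2$. So the Novikov complex is equivalent to a complex of stably free modules in degrees $m$ and $m+1$. We make them free by adding trivial summands, and apply Pajitnov's theorem. \qed

\subsection{A free summand}
From now on $n=2m$, and $\varphi\colon\Gamma\to\Z$ is a geodesic epimorphism with kernel $K$ that is $\Z$-good through degree $m-1$. Let $\Lambda$ be its integral Novikov ring.

By Poincar\'e duality there are partial contractions $h$ of the Novikov complex in degrees $\leq m-1$ and in degrees $\geq m+1$. The map $\Pi=1-\partial h-h\partial$ on $C_m$ is idempotent, and $\partial\Pi=\Pi\partial=0$. The complex is equivalent to the image $P$ of $\Pi$, placed in degree $m$. This module is stably free of rank $|\chi(M)|$, and we may suppose that $|\chi(M)|\geq2$.

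As in \eqref{push:eqn}, we can take $h$ to be a finite matrix times a geometric series in a finite matrix that raises the height. Then the height of the terms of $\Pi$ grows linearly with their word length. So $\Pi$ is defined, and plays the same role, for every perturbation of $\varphi$.

\begin{lemma}\label{summand:lemma}
After a perturbation, $P$ has a non-zero free summand.
\end{lemma}
\begin{proof}
Over $\Q$ we have $H_m(\Gamma;D_\Gamma)\neq0$. By Lemma \ref{Kielak:lemma}, after a perturbation there are a cycle $x$ and a cocycle $f$ over the rational Novikov ring with $f(x)=1$. We truncate them, clear denominators, and compose with $\Pi$. This gives an integral cycle $x\in P$ and a cocycle $f$ with
$$f(x)=q+(\text{terms of positive height})$$
for some integer $q>0$. After dividing $x$ by the greatest common divisor of its coefficients, we may suppose that $x$ is non-zero modulo every prime.

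For each prime $p$ dividing $q$, pick a cell of $\Hy^n$ whose coefficient in $x$ is not divisible by $p$. Pass to the cyclic cover $\varphi^{-1}(N\Z)$, with $N$ larger than the height of each of these cells above the bottom of $x$. We regard $x$ as a chain of this cover, and replace $f$ with its component in the smaller Novikov ring. The coordinate of the chosen cell is a functional whose value on $x$ has its lowest terms in $\Z K$, and these are non-zero modulo $p$. By the Chinese Remainder Theorem we get a single functional $f'$ with
$$f'(x)=b+(\text{terms of positive height}),$$
where $b\in\Z K$ is non-zero modulo every prime dividing $q$. By truncating and composing with $\Pi$ again, we may suppose that $x,f,f'$ are defined for all perturbations of $\varphi$.

By Lemma \ref{DVR:lemma}, $b$ is invertible in some $\calR_j(\Z/q)$. Its inverse has entries of degree zero, as $b$ does. So there are $c,c'\in\calR_j(\Z)$ with entries of degree zero such that $cb-qc'=1$. Perturb $\varphi$ by a small multiple of a class adapted to $c$ and $c'$. For the new height, $(cf'-c'f)(x)$ is the identity matrix plus a matrix that raises the height. It is invertible, so the columns of $x$ span a free summand of $P$.
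\end{proof}

\subsection{A free module}
Let $\Lambda_N\subset\Lambda$ be the Novikov ring of the cyclic cover $\varphi^{-1}(N\Z)$. The module $P$ of this cover is obtained by restricting scalars.

\begin{lemma}\label{free:lemma}
If $P$ has a non-zero free summand, then $P$ is free over $\Lambda_N$ for large $N$.
\end{lemma}
\begin{proof}
Write $P=\Lambda\oplus P'$, where $P'$ is the kernel of a surjection $u\colon\Lambda^a\to\Lambda^b$ with $a>b$. A high truncation of $u$ differs from $u$ by an automorphism of $\Lambda^a$, so we may suppose that $u$ has entries in $\Z\Gamma$. Over $\Lambda_N$ the source and the target have $a$ and $b$ generators at each \emph{level} in $\Z/N$. The map $u$ changes levels by at most some $c$ independent of $N$.

For $0\leq w\leq N$, let $M_w$ be the preimage under $u$ of the span of the levels $0,\ldots,w-1$. Then $M_0=P'$, the module $M_N$ is the whole source, and $M_{w+1}/M_w\cong\Lambda_N^b$. For $w\geq2c$, the module $M_w$ contains the generators of levels $c,\ldots,w-c-1$. They span a free summand of rank $a(w-2c)$, and we call $M'_w$ the quotient. We get
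$$M'_w\oplus\Lambda_N^b\cong M'_{w+1}\oplus\Lambda_N^a.$$

Fix $w_0$ with $a(w_0-2c)\geq b$. Since $a>b$, induction on $w\geq w_0$ shows that $M_{w_0}$ is the sum of $M'_w$ and a free module of rank at least $b$. The module $M'_N$ is free, so $M_{w_0}\cong P'\oplus\Lambda_N^{bw_0}$ is free. Hence $P\cong P'\oplus\Lambda_N^N$ is free for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{main:teo}}
We take $n_0\geq6$ as in Proposition \ref{random:prop}, and start with the class that it provides. By Theorem \ref{vanishing:teo} and Proposition \ref{integral:prop}, we perturb it so that it is $\Z$-good through degree $m-1$. By Lemmas \ref{summand:lemma} and \ref{free:lemma}, after one more perturbation and a cyclic cover, its Novikov complex is equivalent to a free module in degree $m$. All these operations preserve the conclusion of Proposition \ref{random:prop}, so the kernel is finitely presented. Pajitnov's theorem gives a Morse function whose critical points all have index $m$. Their number is $|\chi(M)|$, so the function is perfect. \qed

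\end{document}
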